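\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Om}{\Omega}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title{Below the natural exponent, $p$-harmonic functions\\ are not determined by their boundary data}
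\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the boundary value problems for the homogeneous $p$-Laplace equation lose uniqueness immediately below the energy class. In every smooth bounded domain of $\RR^n$, $n\ge2$, we construct a one-parameter family of scalar $p$-harmonic functions, all in $W^{1,q}$ for every $q<p$, which have the same Dirichlet data if $1<p<2$ and the same Neumann data if $p>2$. \emph{There is no right-hand side, and the solutions are continuously differentiable in the interior.} The same non-uniqueness holds for the parabolic equation. The integrability of the examples is optimal in the logarithmic scale. In the plane the answer is complete: uniqueness survives below the natural exponent exactly when $p\ge2$ for the Dirichlet problem, and exactly when $p\le2$ for the Neumann problem. The main step is the construction of a planar $p$-harmonic function whose gradient has a prescribed size near a Cantor subset of the boundary.
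\end{abstract}

\section{Introduction}

This paper concerns uniqueness for the boundary value problems attached to the equations
\begin{equation}\label{ell}
\dv A(\nabla u)=0\quad\text{in }\Om,\qquad A(\xi):=|\xi|^{p-2}\xi,
\end{equation}
and
\begin{equation}\label{par}
w_t-\dv A(\nabla w)=0\quad\text{in }\Om\times(0,T),
\end{equation}
where $\Om\subset\RR^n$ is a bounded domain and $1<p<\infty$.

When gradients lie in $L^p$, uniqueness follows by testing with the difference of two solutions. The equations remain meaningful for gradients in $L^q$ with $\max\{1,p-1\}\le q<p$, but this test function is then lost. Solutions in this larger class are called \emph{very weak}. For $q$ close to $p$ their regularity is well understood. Iwaniec and Sbordone \cite{IS} and Lewis \cite{Le} proved that they have locally finite energy. Kinnunen and Lewis \cite{KL} obtained the parabolic counterpart, and Adimurthi and Byun \cite{AB} carried it up to the lateral boundary for zero boundary values. A priori estimates and existence in $W^{1,q}$ are also available in this range; see \cite{IS,BS}.

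The remaining part of well-posedness is uniqueness: is there a $q<p$ for which a solution in $W^{1,q}$ is determined by its data? This question goes back to the work of Iwaniec and Sbordone. To our knowledge, positive answers have been confined to logarithmic enlargements of the energy class, namely the grand Sobolev spaces in \cite{GIS} and Zygmund classes in \cite{FGM}. The counterexamples of Colombo and Tione \cite{CT} have $q$ near $\max\{1,p-1\}$ and infinite energy in every ball, so they cannot reach exponents near $p$. For the homogeneous equation \eqref{ell} there is good reason to expect uniqueness: when $q$ is close to $p$, the solutions are of class $C^1$ and obey the comparison principle in every compactly contained subdomain. For measure data with traces of finite energy, uniqueness of the solutions obtained by approximation was recently established in \cite{SOLA}.

We show that uniqueness nevertheless fails. Let $\cX^\theta(\Om)$ be the space of $u\in W^{1,1}(\Om)$ with
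\[
\int_\Om\frac{|\nabla u|^p}{\log^\theta(e+|\nabla u|)}<\infty,\qquad\text{and put}\qquad\theta_*:=\frac{2p}{|p-2|}.
\]
Each $\cX^\theta(\Om)$ is contained in $W^{1,q}(\Om)$ for all $q<p$. Boundary data are understood as in Definition \ref{def}. Our main theorem is the following.

\begin{theorem}\label{main}
Let $n\ge2$, let $1<p<\infty$ with $p\ne2$, and let $\Om\subset\RR^n$ be a bounded domain with $C^\infty$ boundary. There are $p$-harmonic functions $u_c$, $c\in\RR$, in $\Om$, with pairwise different gradients, which belong to $\cX^\theta(\Om)$ for every $\theta>\theta_*$ and have the following properties.
\begin{enumerate}
\item[(i)] If $p<2$, all the $u_c$ have the same Dirichlet data. Moreover $0\le u_c-u_{c'}\le c-c'$ for $c'<c$. There is a compact set $\Sigma\subset\partial\Om$ of Hausdorff dimension at most $n-p$ such that the $u_c$ are continuous on $\overline\Om\setminus\Sigma$ and coincide on $\partial\Om\setminus\Sigma$.
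\item[(ii)] If $p>2$, all the $u_c$ have the same Neumann data.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{mainpar}
Let $n,p,\Om$ be as above and let $T>0$. There are pairwise different local weak solutions $w_c\in C([0,T];L^2(\Om))$, $c\in\RR$, of \eqref{par} with the same initial value and with
\[
\int_0^T\!\!\int_\Om\frac{|\nabla w_c|^p}{\log^\theta(e+|\nabla w_c|)}<\infty\qquad\text{for every }\theta>\theta_*.
\]
They have the same time-independent lateral Dirichlet data if $p<2$, and the same time-independent lateral Neumann data if $p>2$.
\end{theorem}

Neither the exponent $\theta_*$ nor the pairing of the boundary condition with the sign of $p-2$ is an artifact of the construction.

\begin{theorem}\label{sharp}
Let $\Om\subset\RR^n$ be a bounded domain with $C^\infty$ boundary.
\begin{enumerate}
\item[(i)] Let $p\ne2$. Two very weak solutions of \eqref{ell} in $\cX^{\theta_*}(\Om)$ with the same Dirichlet data, or with the same Neumann data, have the same gradient.
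\item[(ii)] Let $n=2$ and let $\Om$ be simply connected. There is a $q\in(1,p)$ such that the $p$-harmonic functions in $W^{1,q}(\Om)$ are determined by their Dirichlet data if and only if $p\ge2$. There is a $q\in(1,p)$ such that they are determined up to constants by their Neumann data if and only if $p\le2$.
\end{enumerate}
\end{theorem}

Part (i) is a short refinement of the arguments in \cite{GIS,FGM}, where the exponent reached is $\theta_*/2$. It is included to show that Theorem \ref{main} is optimal.

\begin{remark}
Let $p<2$ and let $\Om$ be the unit ball. The dilates $u_c(\varrho\,\cdot)$ are solutions in $C^1(\overline\Om)$ and tend to $u_c$ in $W^{1,q}$ as $\varrho\uparrow1$. Their traces have a limit that does not depend on $c$. Thus the classical solution operator has no continuous extension from $W^{1-1/q,q}(\partial\Om)$ to $L^1(\Om)$ for any $q\in(1,p)$, and approximation of the data does not select a solution.
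\end{remark}

\begin{remark}
For $p>n$, the Dirichlet problem has at most one $p$-harmonic solution in $W^{1,q}$ when $q>n$, by the comparison principle. We do not settle the Dirichlet problem for $2<p\le n$, nor the Neumann problem for $p<2$ and $n\ge3$.
\end{remark}

The idea is as follows. The difference of two solutions near $u$ behaves like a potential in a medium of conductivity $|\nabla u|^{p-2}$. Suppose that $|\nabla u|$ is very large in a thin layer along the boundary, away from a Cantor set, and small in the cones above that set. For $p<2$ the layer insulates and the cones conduct. The value of the potential on the Cantor set is then a free parameter which the trace cannot see. For $p>2$ conductor and insulator change places.

With a freely chosen coefficient, this geometry is the one used for the Lavrentiev gap by Zhikov \cite{Zh} and by Balci, Diening and Surnachev \cite{BDS}, and our test functions are modelled on theirs. Here the coefficient is not free, since it must come from an exact solution. We produce that solution from the quasiregularity of the complex gradient \cite{BI,AIM}, by prescribing its boundary modulus and placing critical points of high order in the cones. Oscillating boundary layers for the $p$-Laplacian appear in the work of Wolff \cite{Wo} and of Llorente, Manfredi and Wu \cite{LMW}, which concerns bounded solutions and null sets rather than Sobolev traces.

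Section \ref{s2} fixes the notation and recalls the tools. In Section \ref{s3} we construct the planar $p$-harmonic function. In Section \ref{s4} we transfer it to $\Om$ and build the test functions. The theorems are proved in Section \ref{s5}.

\section{Preliminaries}\label{s2}

\subsection{Notations}
We write $p'=p/(p-1)$. Points of the upper half-plane $\HH$ are $z=x+iy$. We use $D$ for the gradient in $\HH$ and $\nabla$ for the gradient in $\Om$. The constants in $\lesssim$ and $\approx$ depend on $n,p,\Om$, and on $\theta$ or $c$ where these occur. For an interval $I$, the concentric interval of three times its length is $3I$.

\subsection{Very weak solution}
\begin{definition}\label{def}
A function $u\in W^{1,q}(\Om)$, $q\ge\max\{1,p-1\}$, is a \emph{very weak solution} of \eqref{ell} if $\int_\Om A(\nabla u)\cdot\nabla f=0$ for all $f\in C_c^\infty(\Om)$. A distributional solution in $W^{1,p}_{\rm loc}$ is called \emph{$p$-harmonic}; it is then locally of class $C^{1,\beta}$ for some $\beta>0$. Two very weak solutions $u_1,u_2$ have the same \emph{Dirichlet data} if $u_1-u_2\in W^{1,1}_0(\Om)$. They have the same \emph{Neumann data} if
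\[
\int_\Om A(\nabla u_1)\cdot\nabla f=\int_\Om A(\nabla u_2)\cdot\nabla f\qquad\text{for all }f\in C^\infty(\overline\Om).
\]
For \eqref{par} these conditions are imposed at almost every time, and $\int_\Om w_tf$ is added to each side of the last identity.
\end{definition}

\subsection{The nonlinear structure}
Set $\Psi(\xi,\eta):=\frac1p|\xi+\eta|^p-\frac1p|\xi|^p-A(\xi)\cdot\eta$. This function is convex in $\eta$, and it is well known (see \cite{DE}) that
\begin{equation}\label{psi}
\begin{gathered}
\Psi(\xi,\eta)\approx(A(\xi+\eta)-A(\xi))\cdot\eta\approx(|\xi|+|\eta|)^{p-2}|\eta|^2,\\
|A(\xi+\eta)-A(\xi)|\approx(|\xi|+|\eta|)^{p-2}|\eta|.
\end{gathered}
\end{equation}
It follows that $\Psi(\xi,\eta_1+\eta_2)\lesssim\Psi(\xi,\eta_1)+\Psi(\xi,\eta_2)$ and that
\begin{align}
&|\eta|^p\lesssim\Psi(\xi,\eta)+|\xi|^p,\label{psi1}\\
&|A(\xi+\eta)-A(\xi)|^{p'}\lesssim\Psi(\xi,\eta)\lesssim\min\{|\eta|^p,|\xi|^{p-2}|\eta|^2\}&&\text{if }p<2,\label{psi2}\\
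&\Psi(\xi,\eta)\approx|\eta|^p+|\xi|^{p-2}|\eta|^2&&\text{if }p>2.\label{psi3}
\end{align}

\subsection{Quasiconformal maps}
Put
\[
a:=\sqrt{p-1},\qquad\nu:=\frac{1-a}{1+a},\qquad K:=\frac{1+|\nu|}{1-|\nu|},\qquad\alpha:=\frac1K.
\]
Let $\cQ$ be the set of $K$-quasiconformal maps $\chi$ of $\CC$ which fix $0$ and $1$ and satisfy $\chi(\bar z)=\overline{\chi(z)}$. These maps are increasing on $\RR$ and preserve $\HH$. We use three classical facts; see \cite[Chapters 3 and 5]{AIM}.
\begin{enumerate}
\item[(Q1)] The set $\cQ$ is compact for locally uniform convergence.
\item[(Q2)] If $|\mu|\le|\nu|$ a.e.\ in $\HH$, there is a unique $\chi^\mu\in\cQ$ with $\chi^\mu_{\bar z}=\mu\chi^\mu_z$ a.e.\ in $\HH$. If $\mu_i\to\mu$ a.e.\ and $|\mu_i|\le|\nu|$, then $\chi^{\mu_i}\to\chi^\mu$ locally uniformly.
\item[(Q3)] If $\chi\in\cQ$ and $|z_1-z|\le t|z_2-z|$, then $|\chi(z_1)-\chi(z)|\le C_K\max\{t^\alpha,t^K\}\,|\chi(z_2)-\chi(z)|$.
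\end{enumerate}

\subsection{A few well known lemmas}
The first lemma is the converse of a computation in \cite[Chapter 16]{AIM}. We include the proof.

\begin{lemma}\label{beltrami}
Let $F\in W^{1,2}_{\rm loc}(\HH;\CC)$ be continuous, have isolated zeros, and satisfy $F_{\bar z}=\nu(\overline F/F)F_z$ a.e. Then there is a $p$-harmonic $v\in C^1(\HH)$ with $|Dv|=|F|^{1/a}$.
\end{lemma}

\begin{proof}
Away from the zeros, write locally $F=e^{aP+iQ}$ with $P,Q$ real. Let $\partial_1,\partial_2$ be the derivatives in the directions $e_1=(\cos Q,-\sin Q)$ and $e_2=(\sin Q,\cos Q)$. Then $\partial_1+i\partial_2=2e^{iQ}\partial_{\bar z}$ and $\partial_1-i\partial_2=2e^{-iQ}\partial_z$. Since $(1-\nu)/(1+\nu)=a$, the equation reads $a\,\partial_1(aP+iQ)=-i\,\partial_2(aP+iQ)$, that is,
\[
\partial_2Q=(p-1)\partial_1P,\qquad\partial_1Q=-\partial_2P.
\]
The field $\xi=e^Pe_1$ is globally defined and extends continuously by $0$ to the zeros of $F$. Away from the zeros,
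\[
\curl\xi=-e^P(\partial_2P+\partial_1Q)=0,\qquad\dv A(\xi)=e^{(p-1)P}\big((p-1)\partial_1P-\partial_2Q\big)=0.
\]
Isolated points are removable for these identities because the fields are locally bounded. Hence $\xi=Dv$ for a $p$-harmonic function $v$.
\end{proof}

The next lemma is the usual Lipschitz truncation \cite{Le,DMS}. The function $H$ is the maximal function of the gradient of an extension of $h$ to $\RR^n$.

\begin{lemma}\label{trunc}
Let $\Om$ be smooth and bounded, let $1<r_0<p$, and let $h$ belong to $W^{1,r_0}(\Om)$ (respectively $W_0^{1,r_0}(\Om)$). There is $H\ge|\nabla h|$ such that $\|H\|_{L^r(\Om)}\le C\|\nabla h\|_{L^r(\Om)}$ uniformly for $r_0\le r\le p$, and such that the following holds. For each $\lambda>0$ there is a Lipschitz function $h_\lambda$ (respectively, one vanishing on $\partial\Om$) with $|\nabla h_\lambda|\le C\lambda$ in $\Om$ and $\nabla h_\lambda=\nabla h$ a.e.\ on $\{H\le\lambda\}$.
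\end{lemma}

We also need the basic existence theorem for gradient flows \cite[Chapter III]{Br}.

\begin{lemma}\label{flow}
Let $\Phi:L^2(\Om)\to(-\infty,\infty]$ be convex and lower semicontinuous, with dense domain. There is $h\in C([0,\infty);L^2(\Om))$, locally Lipschitz on $(0,\infty)$, with $h(0)=0$ and $-h'(t)\in\partial\Phi(h(t))$ for a.e.\ $t$. For every $f$ in the domain of $\Phi$,
\[
\int_0^T\Phi(h(t))\,dt\le T\Phi(f)+\tfrac12\|f\|_{L^2}^2.
\]
\end{lemma}

\section{Construction of the $p$-harmonic function}\label{s3}

From now on $p\ne2$ and $s:=\min\{p,p'\}\in(1,2)$. Note that $\theta_*=2s/(2-s)$.

\subsection{The Cantor set}
For $k\ge0$ let $\kappa_k:=k+k_0$, where $k_0\ge3$, and define
\[
V_k:=\kappa_k^{s-1}(\log\kappa_k)^2,\qquad\ell_k^{2-s}:=2^{-k}\frac{V_k}{V_0},\qquad M_k^{2-s}:=\kappa_k^s(\log\kappa_k)^{4+1/\alpha},\qquad W_k:=\frac{M_k}{\ell_k}.
\]
Since $\lambda_0:=2^{-1/(2-s)}<\frac12$, we can fix $k_0$ so large that
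\[
\lambda_0\le\ell_{k+1}/\ell_k\le\lambda_1<\tfrac12\qquad\text{for all }k.
\]
Then $1\le W_{k+1}/W_k\lesssim1$ and $\log W_k\approx\kappa_k$. Also
\begin{equation}\label{energy}
2^k\ell_k^2W_k^s\approx V_kM_k^s=\kappa_k^{\theta_*-1}(\log\kappa_k)^{C}
\end{equation}
for some $C=C(p)$.

Let $\cD_0=\{[0,1]\}$. The family $\cD_{k+1}$ is obtained by replacing each $I\in\cD_k$ by the two closed subintervals of length $\ell_{k+1}$ at its ends. Let $E$ be the resulting Cantor set. Since $V_k$ grows polynomially, $E$ has Hausdorff dimension at most $2-s$.

Put $\rho(z):=\dist(z,E)$. The \emph{level} $j(z)$ of a point $z\notin E$ is the integer $j$ with $\ell_{j+1}<\rho(z)\le\ell_j$, and $j(z):=0$ if $\rho(z)>1$. The points of level $j$ satisfy
\begin{equation}\label{meas}
|\{x\in(-3,3):j(x)=j\}|\lesssim2^j\ell_j,\qquad|\{z\in(-3,3)\times(0,3):j(z)=j\}|\lesssim2^j\ell_j^2.
\end{equation}
The union of the cones above $E$, truncated at height $3$, is
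\[
\Gamma:=\{x+iy:\ \rho(x)\le y,\ 0<y<3\}.
\]
On $\Gamma$ we have $y\approx\rho(z)\approx\ell_{j(z)}$. The goal of this section is the following proposition.

\begin{proposition}\label{planar}
There are a $p$-harmonic function $v\in C^1(\HH)$ and $c_0\in(0,1)$ such that, for $z=x+iy\in\HH$ and $j=j(z)$,
\begin{align}
|Dv(z)|^p&\lesssim W_j^s,\label{upper}\\
|Dv(z)|^p&\gtrsim W_j^s\qquad\text{if }y\le\tau_j:=c_0\,\ell_j(\log\kappa_j)^{-1/\alpha}.\label{lower}
\end{align}
Moreover
\begin{equation}\label{cone}
\int_\Gamma|Dv|^p<\infty.
\end{equation}
\end{proposition}

\subsection{Estimates for harmonic measure and the Green function}
Fix $\chi\in\cQ$. No constant below depends on $\chi$. For $I\in\cD_k$ with left endpoint $x_I$, put $z_I:=x_I+i\ell_k$, and let $\sigma(I)$ be the length of $\chi(I)$. By (Q3),
\[
|\chi(3I)|\approx\im\chi(z_I)\approx\sigma(I),
\]
and the image of the middle gap of $I$ also has length comparable to $\sigma(I)$. Hence there is $\vartheta\in(0,1)$ such that
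\begin{equation}\label{decay}
\sum_{I\in\cD_k,\ I\subset I'}\sigma(I)\le\vartheta^{k-j}\sigma(I')\qquad\text{for }I'\in\cD_j\text{ and }k\ge j.
\end{equation}
We increase $\vartheta$ so that $\vartheta\ge\lambda_1^\alpha$. Put
\[
E_k:=\{x\in\RR:\rho(x)\le\ell_k\}=\bigcup_{I\in\cD_k}3I.
\]
For $z,z'\in\HH$ and $S\subset\RR$ define
\begin{gather*}
\omega_z(S):=\frac1\pi\int_{\chi(S)}\frac{\im\chi(z)}{|t-\chi(z)|^2}\,dt,\\
G(z,z'):=\log\left|\frac{\chi(z)-\overline{\chi(z')}}{\chi(z)-\chi(z')}\right|=\frac12\log\left(1+\frac{4\im\chi(z)\im\chi(z')}{|\chi(z)-\chi(z')|^2}\right).
\end{gather*}

\begin{lemma}\label{pot}
There are $c_0\in(0,1)$ and $c_1>0$, depending only on $p$, such that the following hold for $z=x+iy\in\HH$ and $j=j(z)$.
\begin{enumerate}
\item[(a)] If $k\ge j$, then $\omega_z(E_k)\lesssim\vartheta^{k-j}$. If $k\le j$, then $1-\omega_z(E_k)\lesssim\vartheta^{j-k}$.
\item[(b)] If $y\le c_0\ell_j$, then $\sum_{I\in\cD_k}G(z,z_I)\lesssim(y/\ell_j)^\alpha\vartheta^{|k-j|}$ for all $k\ge0$.
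\item[(c)] If $z\in\Gamma$, then $G(z,z_I)\ge c_1$ for some $I\in\cD_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho=\rho(z)$, $Y=\im\chi(z)$ and $\Theta(r)=|\chi(z+r)-\chi(z)|$. By (Q3), $|\chi(z')-\chi(z)|\approx\Theta(|z'-z|)$. Also $\Theta$ takes comparable values at comparable arguments, and $\Theta(r)\lesssim(r/R)^\alpha\Theta(R)$ for $r\le R$. Taking $z'=\bar z$ gives $Y\approx\Theta(y)$.

For $I\in\cD_k$ put $d_I:=\dist(z,I)+\ell_k$, so that $d_I\ge\rho\ge y$. We first show that
\begin{equation}\label{Tk}
T_k:=\sum_{I\in\cD_k}\frac{Y\sigma(I)}{\Theta(d_I)^2}\lesssim\Big(\frac y\rho\Big)^\alpha\vartheta^{|k-j|}.
\end{equation}
Let $R=\max\{\ell_k,\rho\}$. The intervals with $2^iR\le d_I<2^{i+1}R$ are disjoint and lie within distance $2^{i+1}R$ of $z$. Their images therefore have total length $\lesssim\Theta(2^iR)$. Hence
\[
T_k\lesssim\sum_{i\ge0}\frac{\Theta(y)}{\Theta(2^iR)}\lesssim\Big(\frac yR\Big)^\alpha.
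\]
For $k\le j$ we have $R\ge\lambda_1^{k-j}\rho$, which gives \eqref{Tk}. For $k>j$, let $I'\in\cD_j$ contain $I$. Then $d_{I'}\le d_I+\ell_j\lesssim d_I$, because $\ell_j\lesssim\rho$. So $T_k\lesssim\vartheta^{k-j}T_j$ by \eqref{decay}, and \eqref{Tk} follows.

Fix $j_0$ with $\lambda_1^{j_0-1}\le\frac14$. If $k\ge j+j_0$ and $I\in\cD_k$, then $\ell_k\le\rho/4$ and so $\dist(z,I)\ge3\ell_k$. Consequently
\begin{equation}\label{far}
\dist(z,3I)\ge\tfrac12d_I,\qquad|z-z_I|\ge\tfrac12d_I.
\end{equation}

(a) For $k\ge j+j_0$, \eqref{far} gives $\omega_z(E_k)\lesssim T_k\lesssim\vartheta^{k-j}$. For $j\le k<j+j_0$ both assertions are trivial. If $k<j$, the points of $\RR\setminus E_k$ are at distance at least $\ell_k-\ell_j\ge\ell_k/2$ from $z$. Hence
\[
1-\omega_z(E_k)\lesssim\frac Y{\Theta(\ell_k)}\lesssim\Big(\frac{\ell_j}{\ell_k}\Big)^\alpha\le\vartheta^{j-k}.
\]

(b) Take $c_0=\lambda_0^{j_0}/2$. If $k<j+j_0$, then $y\le\ell_k/2$, so $|z-z_I|\ge\ell_k/2$. Also $|z-z_I|\ge\dist(z,I)-\ell_k$, and therefore $|z-z_I|\ge d_I/5$. By \eqref{far}, this bound holds for the remaining $k$ as well. Using $\log(1+t)\le t$, we obtain $G(z,z_I)\lesssim Y\sigma(I)/\Theta(d_I)^2$. Now apply \eqref{Tk} and $\rho\gtrsim\ell_j$.

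(c) Let $I\in\cD_j$ contain a point of $E$ nearest to $z$. Then $|z-z_I|\lesssim y\approx\im z_I$. By (Q3), $|\chi(z)-\chi(z_I)|\lesssim\min\{\im\chi(z),\im\chi(z_I)\}$, which proves the claim.
\end{proof}

\subsection{The fixed point argument}
Let $\gamma:=as/p$ and define
\[
b_k:=\gamma\log(W_k/W_{k-1})\quad(k\ge1),\qquad m_k:=\lceil N\log\kappa_k\rceil\quad(k\ge0).
\]
The numbers $b_k$ are nonnegative and bounded. The constant $N=N(p)\ge1$ is chosen at the end of this section. For $\chi\in\cQ$ and $\zeta\in\HH$ set
\[
B_\chi(\zeta):=\exp\left(\sum_{k\ge1}\frac{b_k}{\pi i}\int_{\chi(E_k)}\frac{dt}{t-\zeta}\right)\prod_{k\ge0}\prod_{I\in\cD_k}\left(\frac{\zeta-\chi(z_I)}{\zeta-\overline{\chi(z_I)}}\right)^{m_k},\qquad F_\chi:=B_\chi\circ\chi.
\]
By \eqref{decay} and $\sigma([0,1])=1$, we have
\[
\left|\int_{\chi(E_k)}\frac{dt}{t-\zeta}\right|+\sum_{I\in\cD_k}\left|1-\frac{\zeta-\chi(z_I)}{\zeta-\overline{\chi(z_I)}}\right|\lesssim\frac{\vartheta^k}{\im\zeta}.
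\]
So the series and the product converge locally uniformly in $\zeta$, uniformly in $\chi$. Each of their terms depends continuously on $\chi$. Thus $B_\chi$ is holomorphic, the zeros of $F_\chi$ are exactly the points $z_I$, and $\chi\mapsto F_\chi$ is continuous for locally uniform convergence in $\HH$. Moreover
\begin{equation}\label{logF}
\log|F_\chi(z)|=\sum_{k\ge1}b_k\,\omega_z(E_k)-\sum_{k\ge0}m_k\sum_{I\in\cD_k}G(z,z_I).
\end{equation}

\begin{lemma}\label{fixed}
There is $\chi\in\cQ$ such that $F=F_\chi$ satisfies $F_{\bar z}=\nu(\overline F/F)F_z$ a.e.\ in $\HH$.
\end{lemma}

\begin{proof}
We use the classical fixed point scheme for quasilinear Beltrami equations. Let $\mathcal M$ be the closed convex subset of $L^2(\HH,e^{-|z|^2}dx\,dy;\CC)$ defined by $|\mu|\le|\nu|$. The map $\mu\mapsto\chi^\mu$ is continuous from $\mathcal M$ to $\cQ$, by (Q2) and a subsequence argument. The map $\chi\mapsto\nu\overline{F_\chi}/F_\chi$ is continuous from $\cQ$ to $\mathcal M$, by dominated convergence. Their composition has relatively compact image by (Q1), so it has a fixed point $\mu$ by Schauder's theorem. Take $\chi=\chi^\mu$. Since $B_\chi$ is holomorphic, $F\in W^{1,2}_{\rm loc}$ and $F_{\bar z}=\mu F_z=\nu(\overline F/F)F_z$.
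\end{proof}

\begin{proof}[Proof of Proposition \ref{planar}]
Take $F$ from Lemma \ref{fixed} and $v$ from Lemma \ref{beltrami}. Then $|Dv|^p=|F|^{s/\gamma}$. By Lemma \ref{pot}(a), the first sum in \eqref{logF} equals
\[
\sum_{k=1}^jb_k+O(1)=\gamma\log W_j+O(1).
\]
The second sum is nonnegative, and \eqref{upper} follows.

If $y\le\tau_j$, we use Lemma \ref{pot}(b) and $m_k\lesssim m_j(1+|k-j|)$. They bound the second sum by $Cm_j(y/\ell_j)^\alpha\le CN$. This gives \eqref{lower}.

If $z\in\Gamma$, the second sum is at least $c_1m_j$ by Lemma \ref{pot}(c). Hence $|Dv(z)|^p\lesssim W_j^s\kappa_j^{-c_1Ns/\gamma}$. Choose $N$ with $c_1Ns/\gamma\ge\theta_*+1$. Then \eqref{energy} and \eqref{meas} give \eqref{cone}.
\end{proof}

\section{Construction of test functions}\label{s4}

\subsection{An approximate solution in $\Om$}
Near a point of $\partial\Om$ we use coordinates $(x,x',y)\in\RR\times\RR^{n-2}\times[0,\infty)$, where $y$ is the distance to $\partial\Om$. On $\partial\Om$, the pair $(x,x')$ are Fermi coordinates relative to a hypersurface of $\partial\Om$, with $x$ the signed geodesic distance from it. They are extended to be constant along normals. If $n=2$, then $x$ is arclength and $x'$ is absent. In these coordinates the Euclidean metric $g$ satisfies
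\begin{equation}\label{metric}
g_{yy}=1,\qquad g_{xy}=g_{x'y}=0,\qquad g_{xx}=1+O(y),\qquad g_{xx'}=O(y).
\end{equation}
Write $\cP_m:=(-m,m)^{n-1}\times[0,m)$. After a dilation of $\Om$, which does not affect the theorems, the coordinates are defined and smooth near $\overline{\cP_3}$. We regard functions of $z=x+iy$ as functions on $\cP_3$, and put
\[
\widehat\Gamma:=\{(x,x',y)\in\cP_3:x+iy\in\Gamma\},\qquad\Sigma:=E\times[-3,3]^{n-2}\times\{0\}.
\]

Choose $\eta\in C_c^\infty(\cP_3)$ with $0\le\eta\le1$ and $\eta=1$ on $\cP_2$. Replacing $\eta$ by a power, we may assume that $\eta^{p-1}$ is Lipschitz. Define
\[
U:=\eta v,
\]
extended by zero to $\Om$. Then $U\in C^1(\Om)$ and $|\nabla U|\approx|Dv|$ on $\cP_2$. By \eqref{upper}, $U$ is Lipschitz near every point of $\overline\Om\setminus\Sigma$.

\begin{lemma}\label{approx}
We have $U\in L^2(\Om)$, $\nabla U\in L^p(\widehat\Gamma)$, and $U\in\cX^\theta(\Om)$ for all $\theta>\theta_*$. There are $r\in(p',\infty)$ and $R\in L^r(\Om;\RR^n)$ such that
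\begin{equation}\label{res}
\dv\big(A(\nabla U)-R\big)=0\quad\text{in }\Om.
\end{equation}
\end{lemma}

\begin{proof}
Integrate \eqref{upper} along the vertical segment from $z$ to height $3$. Its points have level at most $j=j(z)$, and those of level $k\ge1$ have height at most $\ell_k$. Thus
\[
|v(z)|\lesssim1+\sum_{k\le j}\ell_kW_k^{s/p}\le1+\sum_{k\le j}M_k\lesssim\kappa_j^C.
\]
By \eqref{meas}, $v\in L^m(\cP_3)$ for every $m<\infty$. Next, \eqref{upper}, \eqref{meas} and \eqref{energy} give
\[
\int_{\cP_3}\frac{|Dv|^p}{\log^\theta(e+|Dv|)}\lesssim\sum_j\kappa_j^{\theta_*-1-\theta}(\log\kappa_j)^C<\infty\qquad\text{for }\theta>\theta_*.
\]
Since $|\nabla U|\lesssim|Dv|+|v|$, these facts and \eqref{cone} prove the first assertions.

Let $e:=v_x\partial_x+v_y\partial_y$, where $\partial_x,\partial_y$ are the coordinate vector fields, and let $Z:=\eta^{p-1}|Dv|^{p-2}e$. By \eqref{metric},
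\[
\nabla U=\eta e+O(y|Dv|+|v|),\qquad|e|=(1+O(y))|Dv|.
\]
With $\delta:=\min\{1,p-1\}$, it follows from \eqref{psi} that $R_1:=A(\nabla U)-Z$ satisfies
\[
|R_1|\lesssim y^\delta|Dv|^{p-1}+|Dv|^{p-1-\delta}|v|^\delta+|v|^{p-1}.
\]
The last two terms lie in $L^r$ for some $r>p'$, because $Dv\in L^m$ for all $m<p$. For the first term, use $y\lesssim\ell_j$ on the points of level $j$. The integral of its $p'$-th power over these points is $\lesssim\ell_j^{\delta p'}V_jM_j^s$, which decays geometrically. Since $W_j$ grows at most geometrically, the series still converges when $p'$ is replaced by a slightly larger exponent.

Finally, let $J=\sqrt{\det g}$. As $v$ is $p$-harmonic in $\HH$,
\[
\dv Z=J^{-1}|Dv|^{p-2}Dv\cdot D(J\eta^{p-1})=:f\quad\text{in }\Om,
\]
and $f\in L^m(\Om)$ for every $m<p'$. Let $R_2$ be the gradient of the Newtonian potential of $f$, so that $\dv R_2=f$. By the Sobolev inequality, $R_2\in L^r(\Om)$ for some $r>p'$. Take $R=R_1+R_2$.
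\end{proof}

Put $q:=r'\in(1,p)$, and for $h\in W^{1,1}(\Om)$ define
\[
\cJ(h):=\int_\Om\Psi(\nabla U,\nabla h),\qquad\cI(h):=\cJ(h)+\int_\Om R\cdot\nabla h\quad\text{whenever }\cJ(h)<\infty.
\]
By \eqref{psi1} and Lemma \ref{approx},
\begin{equation}\label{coercive}
\|\nabla h\|_{L^q(\Om)}^p+\|\nabla h\|^p_{L^p(\widehat\Gamma)}\lesssim1+\cJ(h),\qquad\cI(h)\ge\tfrac12\cJ(h)-C.
\end{equation}
Likewise, \eqref{psi1} gives $|\nabla(U+h)|^p\lesssim\Psi(\nabla U,\nabla h)+|\nabla U|^p$. So if $\cJ(h)<\infty$, then $U+h\in W^{1,p}_{\rm loc}(\Om)$ and
\begin{equation}\label{class}
\int_\Om\frac{|\nabla(U+h)|^p}{\log^\theta(e+|\nabla(U+h)|)}\lesssim1+\cJ(h)\qquad\text{for every }\theta>\theta_*.
\end{equation}

\subsection{The two test functions}
The first function varies only in the layer where $|Dv|$ is large. Let $\tau:[0,\infty)\to[0,\infty)$ be linear on each $[\ell_{j+1},\ell_j]$ and constant on $[1,\infty)$, with $\tau(\ell_j)=\tau_j$ and $\tau(0)=0$. It is nondecreasing and Lipschitz, and $\tau(t)\le c_0t$. Define
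\[
\varphi_0(z):=\min\Big\{1,\frac y{\tau(\rho(x))}\Big\},\qquad\Lambda:=\{x+iy:\ |x|<3,\ 0<y<\tau(\rho(x))\},
\]
with $\varphi_0=1$ when $x\in E$. The function $\varphi_0$ is locally Lipschitz in $\HH$. It equals $1$ on $\Gamma$, and it tends to $0$ as $y\to0$ for every $x\notin E$.

The second function varies only in the cones. Let $\mathfrak m$ be the probability measure on $E$ with $\mathfrak m(I)=2^{-k}$ for $I\in\cD_k$, and define
\[
\psi_0(z):=\frac1{2y}\int_{x-y}^{x+y}\mathfrak m((-\infty,t])\,dt.
\]

\begin{lemma}\label{tests}
In the rectangle $(-3,3)\times(0,3)$ we have $D\varphi_0=0$ a.e.\ outside $\Lambda$ and $D\psi_0=0$ outside $\Gamma$. Moreover
\[
\int_\Lambda|D\varphi_0|+\int_\Lambda|Dv|^{-|p-2|}|D\varphi_0|^2+\int_\Gamma|D\psi_0|^{s'}<\infty.
\]
\end{lemma}

\begin{proof}
On $\Lambda$ we have $|D\varphi_0|\lesssim1/\tau(\rho(x))$, so the first integral is finite. Let $z\in\Lambda$, and let $x$ have level $i$. Then $\rho(x)\le\rho(z)\le2\rho(x)$, so $j(z)\in\{i-1,i\}$ and $y<\tau_i\le\tau_{j(z)}$. Since $|p-2|=p(2-s)/s$, the bound \eqref{lower} gives $|Dv(z)|^{-|p-2|}\lesssim W_i^{s-2}$. Also $\tau(\rho(x))\approx\tau_i$. By \eqref{meas}, the second integral is at most a constant times
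\[
\sum_i\frac{2^i\ell_iW_i^{s-2}}{\tau_i}\approx\sum_iV_iM_i^{s-2}(\log\kappa_i)^{1/\alpha}=\sum_i\frac1{\kappa_i(\log\kappa_i)^2}<\infty.
\]

Differentiating $\psi_0$ gives $|D\psi_0(z)|\lesssim\mathfrak m([x-y,x+y])/y$. This vanishes if $\rho(x)>y$, and it is $\lesssim2^{-j}/\ell_j$ at points of $\Gamma$ of level $j$. So the third integral is at most a constant times
\[
\sum_j2^j\ell_j^2(2^j\ell_j)^{-s'}=\sum_j(2^j\ell_j^{2-s})^{-\frac1{s-1}}\approx\sum_j\frac1{\kappa_j(\log\kappa_j)^{2/(s-1)}}<\infty.\qedhere
\]
\end{proof}

Choose $\eta_1\in C_c^\infty(\cP_2)$ with $0\le\eta_1\le1$ and $\eta_1=1$ near the origin. Define
\[
\varphi:=\eta_1\varphi_0\in W^{1,1}_0(\Om),\qquad\psi:=\eta\psi_0\in W^{1,s'}(\Om),\qquad[f,h]:=\int_{\cP_3}(f_xh_y-f_yh_x)\,dx\,dx'\,dy.
\]
Integration by parts shows that
\begin{equation}\label{null}
[\psi,h]=0\quad\text{for }h\in C_c^\infty(\Om),\qquad[\varphi,h]=0\quad\text{for }h\in C^\infty(\overline\Om).
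\end{equation}
On the other hand, $\psi=\psi_0$ on the support of $\varphi$, and $\varphi=\eta_1$ wherever $D\psi_0\ne0$. Hence $[\psi,\varphi]=[\psi_0,\eta_1]$. We integrate by parts in $\{y>\ve\}$ and note that $\partial_x\psi_0(x,\ve)\,dx$ converges weakly to $\mathfrak m$ as $\ve\to0$. This gives
\begin{equation}\label{pair}
[\psi,\varphi]=-[\varphi,\psi]=-\iint\eta_1(x,x',0)\,d\mathfrak m(x)\,dx'\ne0.
\end{equation}

\begin{lemma}\label{functional}
Define $\cL(h):=[\psi,h]$ if $p<2$, and $\cL(h):=[\varphi,h]$ if $p>2$.
\begin{enumerate}
\item[(a)] If $p<2$, then $\cJ(\varphi)<\infty$ and $\cL(\varphi)\ne0$. If $\cJ(h_i)$ is bounded and $h_i\to h$ in $L^1(\Om)$, then $\cJ(h)\le\liminf\cJ(h_i)$, $\cI(h)\le\liminf\cI(h_i)$ and $\cL(h_i)\to\cL(h)$.
\item[(b)] If $p>2$, let $\mathcal Y$ be the reflexive Banach space of $h\in W^{1,p}(\Om)$ with $|\nabla U|^{\frac{p-2}2}\nabla h\in L^2(\Om)$. Then $\mathcal Y=\{\cJ<\infty\}$ contains $C^\infty(\overline\Om)$ and $\psi$. Moreover $\cL(\psi)\ne0$ and $|\cL(h)|\lesssim\cJ(h)^{1/2}+\cJ(h)^{1/p}$ on $\mathcal Y$.
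\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the non-vanishing is \eqref{pair}.

(a) By \eqref{psi2}, $\Psi(\nabla U,\nabla\varphi)\lesssim1+|Dv|^{p-2}|D\varphi_0|^2\mathbf 1_{\cP_2}$, which is integrable by Lemma \ref{tests}. By \eqref{coercive}, $\nabla h_i\to\nabla h$ weakly in $L^q(\Om)$ and in $L^p(\widehat\Gamma)$. Lower semicontinuity follows from convexity. Finally, $\nabla\psi$ is bounded outside $\widehat\Gamma$ and lies in $L^{p'}(\widehat\Gamma)$, because $s'=p'$. So $\cL(h_i)\to\cL(h)$.

(b) The identity $\mathcal Y=\{\cJ<\infty\}$ is \eqref{psi3}. Smooth functions belong to $\mathcal Y$ because $|\nabla U|^{p-2}\in L^1(\Om)$. Now $s'=p$, so both $\nabla\psi$ and $\nabla U$ lie in $L^p(\widehat\Gamma)$, while $\nabla\psi$ is bounded elsewhere. Hence $\psi\in\mathcal Y$. By the Cauchy--Schwarz inequality and Lemma \ref{tests},
\[
|\cL(h)|\lesssim\Big(\int_\Lambda|Dv|^{2-p}|D\varphi_0|^2\Big)^{1/2}\Big(\int_\Om|\nabla U|^{p-2}|\nabla h|^2\Big)^{1/2}+\int_\Om|\nabla h|\lesssim\cJ(h)^{1/2}+\cJ(h)^{1/p}.\qedhere
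\]
\end{proof}

\section{Proof of the main results}\label{s5}

\subsection{The Dirichlet problem}
\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $p<2$ and $c\in\RR$. Put $\Om_0=\emptyset$ and $\Om_j=\{X\in\Om:\dist(X,\partial\Om)>1/j\}$ for $j\ge1$. Let $u_{c,j}$ be the function which is $p$-harmonic in $\Om_j$, satisfies $u_{c,j}-U-c\varphi\in W_0^{1,p}(\Om_j)$, and equals $U+c\varphi$ in $\Om\setminus\Om_j$. Put $h_j:=u_{c,j}-U\in W_0^{1,1}(\Om)$. By Lemma \ref{functional}(a), $\cJ(h_j)<\infty$.

For $j\le k$ we have $h_j-h_k\in W_0^{1,p}(\Om_k)$. Using first \eqref{res} and then the equation for $u_{c,k}$, we obtain
\begin{equation}\label{cauchy}
\cI(h_j)-\cI(h_k)=\frac1p\int_{\Om_k}\big(|\nabla u_{c,j}|^p-|\nabla u_{c,k}|^p\big)=\int_{\Om_k}\Psi(\nabla u_{c,k},\nabla h_j-\nabla h_k)\ge0.
\end{equation}
So $\cI(h_j)$ is nonincreasing. By \eqref{coercive} it converges, and both $\cJ(h_j)$ and $\|\nabla h_j\|_{L^q}$ are bounded. From \eqref{psi}, \eqref{cauchy} and the Cauchy--Schwarz inequality,
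\[
\Big(\int_\Om|\nabla h_j-\nabla h_k|\Big)^2\lesssim\big(\cI(h_j)-\cI(h_k)\big)\int_\Om\big(|\nabla u_{c,j}|+|\nabla u_{c,k}|\big)^{2-p}.
\]
The last integral is bounded since $2-p<1$. Hence $h_j$ converges in $W_0^{1,1}(\Om)$ to a function $h^c$ with $\cJ(h^c)<\infty$.

Put $u_c:=U+h^c$. Since $|A(\xi)-A(\xi')|\lesssim|\xi-\xi'|^{p-1}$, the fields $A(\nabla u_{c,j})$ converge to $A(\nabla u_c)$ in $L^1(\Om)$. Thus $u_c$ is $p$-harmonic. It lies in $\cX^\theta(\Om)$ for $\theta>\theta_*$ by \eqref{class}, and it has the same trace as $U$.

As $\nabla\psi$ is bounded on $\Om_j$, \eqref{null} extends to $W_0^{1,p}(\Om_j)$. Therefore $\cL(h_j)=c\,\cL(\varphi)$, and Lemma \ref{functional}(a) gives
\[
\cL(h^c)=c\,\cL(\varphi),\qquad\cL(\varphi)\ne0.
\]
So the gradients of the $u_c$ are pairwise different.

Since $0\le\varphi\le1$, the comparison principle gives $0\le u_{c,j}-u_{c',j}\le c-c'$ for $c'<c$, and this passes to the limit. Near a point of $\partial\Om\setminus\Sigma$ the function $U$ is Lipschitz, so $u_c$ has finite $p$-energy there by \eqref{psi1}. By the local boundary regularity theorem \cite{GZ}, $u_c$ is continuous at that point and takes the value of $U$. Finally, $\Sigma$ has dimension at most $(2-p)+(n-2)=n-p$.
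\end{proof}

\subsection{The Neumann problem}
\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $p>2$ and $c\in\RR$. By \eqref{coercive} and Lemma \ref{functional}(b), the functional $\cI-c\cL$ is convex, continuous and coercive on the subspace of $\mathcal Y$ of functions with mean zero. It is invariant under addition of constants, so it has a minimizer $h^c$ in $\mathcal Y$. Put $u_c:=U+h^c$. By \eqref{psi} and dominated convergence we may differentiate under the integral, and we obtain
\begin{equation}\label{EL}
\int_\Om\big(A(\nabla u_c)-A(\nabla U)+R\big)\cdot\nabla f=c\,\cL(f)\qquad\text{for all }f\in\mathcal Y.
\end{equation}
For $f\in C^\infty(\overline\Om)$ the right-hand side vanishes by \eqref{null}. Thus
\[
\int_\Om A(\nabla u_c)\cdot\nabla f=\mathcal N(f):=\int_\Om\big(A(\nabla U)-R\big)\cdot\nabla f.
\]
The functional $\mathcal N$ does not depend on $c$, and it vanishes on $C_c^\infty(\Om)$ by \eqref{res}. So the $u_c$ are $p$-harmonic and have the same Neumann data. They lie in $\cX^\theta(\Om)$ for $\theta>\theta_*$ by \eqref{class}. If $\nabla u_c=\nabla u_{c'}$, then \eqref{EL} with $f=\psi$ gives $(c-c')\cL(\psi)=0$, and hence $c=c'$.
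\end{proof}

\subsection{The parabolic problem}
\begin{proof}[Proof of Theorem \ref{mainpar}]
We define a functional $\Phi_c$ on $L^2(\Om)$, equal to $+\infty$ outside the following domains.
\begin{itemize}
\item If $p<2$, let $\Phi_c=\cI$ on the set of $h\in L^2\cap W_0^{1,1}(\Om)$ with $\cJ(h)<\infty$ and $\cL(h)=c\,\cL(\varphi)$.
\item If $p>2$, let $\Phi_c=\cI-c\cL$ on $\mathcal Y$.
\end{itemize}
In both cases $\Phi_c$ is convex and $\Phi_c\ge\frac14\cJ-C$. It is lower semicontinuous by \eqref{coercive} and Lemma \ref{functional}. Its domain is dense, since it contains $c\varphi+C_c^\infty(\Om)$ when $p<2$ and $C^\infty(\overline\Om)$ when $p>2$.

Let $h^c$ be given by Lemma \ref{flow} and put $w_c:=U+h^c$. Then $w_c\in C([0,T];L^2(\Om))$, $w_c(0)=U$ and $\int_0^T\cJ(h^c(t))\,dt<\infty$. By \eqref{class}, $\nabla w_c$ has the stated integrability, and by \eqref{psi1} it is locally in $L^p$.

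If $p<2$, the domain of $\Phi_c$ is invariant under addition of $f\in C_c^\infty(\Om)$. Differentiating in these directions and using \eqref{res}, we find
\[
\int_\Om\big(\partial_tw_c\,f+A(\nabla w_c)\cdot\nabla f\big)=0\qquad\text{for a.e. }t.
\]
For a.e.\ $t$ we also have $w_c(t)-U\in W_0^{1,1}(\Om)$ and $\cL(w_c(t)-U)=c\,\cL(\varphi)$. So the $w_c$ are different solutions with the same data.

If $p>2$, differentiation in the direction $f\in\mathcal Y$ gives, for a.e.\ $t$,
\[
\int_\Om\partial_tw_c\,f+\int_\Om\big(A(\nabla w_c)-A(\nabla U)+R\big)\cdot\nabla f=c\,\cL(f).
\]
Taking $f\in C^\infty(\overline\Om)$ shows that $w_c$ solves \eqref{par} with Neumann data $\mathcal N$. Taking $f=\psi$ shows that $w_c$ determines $c$.
\end{proof}

\subsection{Sharpness}
\begin{proof}[Proof of Theorem \ref{sharp}]
(i) Let $u_1,u_2$ be the two solutions, and put
\[
h=u_1-u_2,\qquad S=|\nabla u_1|+|\nabla u_2|,\qquad\mathbf f=A(\nabla u_1)-A(\nabla u_2),\qquad d=\mathbf f\cdot\nabla h\ge0.
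\]
Take $H$ and $h_\lambda$ from Lemma \ref{trunc}, in the version matching the boundary condition. Since $\mathbf f\in L^1$, approximation gives $\int_\Om\mathbf f\cdot\nabla h_\lambda=0$. Hence
\[
\int_{\{H\le\lambda\}}d\lesssim\lambda\int_{\{H>\lambda\}}|\mathbf f|.
\]
For small $\ve>0$ put $m=p-\ve$ and
\[
P=\int_\Om|\nabla h|^m,\qquad Y=\int_\Om d\,H^{-\ve},\qquad Z=\int_\Om S^m,
\]
where $dH^{-\ve}:=0$ on $\{H=0\}$. Then $\int_\Om H^m\lesssim P\le Z<\infty$. Multiply the previous inequality by $\ve\lambda^{-1-\ve}$ and integrate over $\lambda>0$. This yields
\begin{equation}\label{Y}
Y\lesssim\ve\int_\Om|\mathbf f|H^{1-\ve}<\infty,
\end{equation}
with constants that, here and below, do not depend on $\ve$.

Let $p<2$. By \eqref{psi} and \eqref{psi2}, $|\mathbf f|^{p'}\lesssim d$ and $|\nabla h|^2\lesssim dS^{2-p}$. H\"older's inequality in \eqref{Y} gives $Y\lesssim\ve Y^{1/p'}P^{1/p}$, so $Y\lesssim\ve^pP$. Also
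\[
P\lesssim\int_\Om(dH^{-\ve})^{m/2}(H^\ve S^{2-p})^{m/2}\lesssim Y^{m/2}Z^{1-m/2}.
\]
Together these give $Y\lesssim\ve^{2p/(2-m)}Z$.

Let $p>2$. Now $|\mathbf f|^2\lesssim dS^{p-2}$ and $|\nabla h|^p\lesssim d$. From \eqref{Y},
\[
Y\lesssim\ve^2\int_\Om S^{p-2}H^{2-\ve}\lesssim\ve^2Z^{(p-2)/m}P^{(2-\ve)/m}.
\]
Also $P\lesssim\int_\Om(dH^{-\ve})^{m/p}H^{\ve m/p}\lesssim Y^{m/p}P^{\ve/p}$, so $P\lesssim Y$. Together these give $Y\lesssim\ve^{2m/(p-2)}Z$.

In both cases $Y\lesssim\ve^{\theta_*}Z$. Since $\ve^{\theta_*}S^{p-\ve}\lesssim1+S^p\log^{-\theta_*}(e+S)$, dominated convergence gives $\ve^{\theta_*}Z\to0$ as $\ve\to0$. By Fatou's lemma $d=0$ a.e., and so $\nabla h=0$.

(ii) The negative statements are contained in Theorem \ref{main}. For $p=2$, uniqueness holds for every $q>1$ by the linear theory. For the Dirichlet problem with $p>2$, take $q\in(2,p)$. Functions in $W^{1,q}(\Om)$ are continuous on $\overline\Om$, so the comparison principle applies.

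For the Neumann problem with $p<2$, take $q$ with $\max\{1,2(p-1)\}<q<p$. Let $u_1,u_2\in W^{1,q}(\Om)$ be $p$-harmonic with the same Neumann data. As $\Om$ is simply connected, we can write $A(\nabla u_i)=(\partial_2u_i^*,-\partial_1u_i^*)$. The functions $u_i^*$ are $p'$-harmonic and belong to $W^{1,q/(p-1)}(\Om)\subset C(\overline\Om)$. Equality of the Neumann data says that the tangential derivative of $u_1^*-u_2^*$ vanishes on the connected curve $\partial\Om$. By the comparison principle, $u_1^*-u_2^*$ is constant in $\Om$. Hence $\nabla u_1=\nabla u_2$.
\end{proof}

\end{document}
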